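\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\vt}{\vartheta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathfrak P}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Smooth observables for pinched Axiom A flows]{Ergodic optimization of smooth observables for pinched Axiom A flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weighted ergodic optimization on a locally maximal hyperbolic set of a smooth flow. Suppose that the range of contraction rates and the range of expansion rates overlap only slightly, as happens when one of them is narrow. We prove that for every $2\le r\le\infty$ an open, dense and prevalent set of $C^r$ observables has a unique minimizing measure, carried by a periodic orbit. The admissible overlap depends neither on $r$ nor on the dimension. In particular the result holds for the geodesic flow of every closed manifold with curvature in $[-a^2,-1]$, where $a>1$ is an absolute constant. For an arbitrary hyperbolic flow we give necessary conditions for a typical minimizing measure to be non-periodic.
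\end{abstract}

\maketitle

\section{Introduction}

\noindent{\bf Context and motivation.}
Ergodic optimization asks which invariant measures minimize the average of an observable $u$. Hunt and Ott \cite{HO} and Yuan and Hunt \cite{YH} conjectured that, for hyperbolic dynamics and a typical smooth $u$, the answer is a single periodic orbit; see the survey \cite{J}. Contreras \cite{C} proved this for expanding maps and generic Lipschitz observables. Huang, Lian, Ma, Xu and Zhang extended it to hyperbolic maps \cite{H1} and to Axiom A attractors of flows \cite{H2}. The latter paper is our starting point. It gives an open and dense set in $C^{0,\alpha}$ and in $C^1$. In higher regularity it shows only that a periodic minimizer, when there is one, can be made stable.

These proofs add to $u$ a small multiple of the distance to a periodic orbit, and such a perturbation is not small in $C^2$. Two later works use random perturbations. Gao, Shen and Zhang \cite{GSZ} reach all $C^r$ for analytic expanding maps of the circle. Hao, Koval and Li \cite{HKL} prove prevalence for Lipschitz functions on subshifts of finite type. Here we treat all $C^r$ for flows in any dimension, under a condition on the Lyapunov exponents that holds on open sets of flows.

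\medskip
\noindent{\bf Summary of the results.}
The \emph{rates} of an ergodic measure are the absolute values of its nonzero Lyapunov exponents. The following is a special case of Theorem \ref{T:main}.

\medskip
\noindent{\bf Theorem A.} {\it For every $\Gamma\ge1$ there is $\e>0$ with the following property. Let $\Lambda$ be an Axiom A attractor, or any basic set other than a fixed point, of a $C^\infty$ flow on a closed manifold $M$. Suppose that for each ergodic measure on $\Lambda$ all rates lie within a factor $\Gamma$ of one another, and either the expansion rates or the contraction rates lie within a factor less than $1+\e$. Then for every $2\le r\le\infty$, each $u$ in an open, dense and prevalent subset of $C^r(M)$ has a unique minimizing measure, and this measure is carried by a periodic orbit.}

\medskip
The theorem applies to every smooth flow that is $C^1$-close to one whose stable or unstable bundle is conformal. For the geodesic flow of a closed manifold with curvature in $[-a^2,-1]$ all rates lie in $[1,a]$. So one absolute constant $a>1$ works for all such manifolds, all dimensions and all $r$.

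Theorem \ref{T:main} also contains a statement valid for every smooth hyperbolic flow. It does not prove the conjecture for all of them; see Section \ref{S:disc}.

\medskip
\noindent{\bf Remarks on techniques of the proof.}
We assume that a typical minimizing measure $\mu$ is not periodic and proceed in three steps.

(1) Concavity of the minimal average shows that almost minimizing orbits have almost the statistics of $\mu$. This forces $\supp\mu$ to be linearly recurrent. A similar principle on word frequencies is used in \cite{HKL}. We also use the lemma of Bressaud and Quas \cite{BQ} and the halving of periodic orbits from \cite{H1,H2}.

(2) Comparing $\mu$ with a shortest nearby periodic orbit, we find a closed polygon of stable and unstable arcs whose vertices lie almost in $\supp\mu$. It corresponds to a cycle among the extensions of a bispecial word, in the language of \cite{Ca}. The alternating Birkhoff sum over its vertices must be tiny. This is a relative of the identities used in \cite{Bou,GSZ}. We show that it fails unless the sides of the polygon lie in fast directions.

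(3) Testing at scale $\delta$ costs a power of $\delta$ that grows with $r$, so the first two steps would give an $\e$ depending on $r$. Lemma \ref{L:scale} removes this dependence by a signature count for moment matrices. It is what allows $r=\infty$.

\medskip
\noindent{\bf Structure of this paper.}
Section \ref{S:set} states the main theorem. Section \ref{S:tools} collects the tools, and Section \ref{S:main} proves the theorem from them. The tools are proved in Section \ref{S:tech}. Section \ref{S:disc} describes what remains open.

\section{Main setting and results}\label{S:set}

Let $M$ be a closed smooth Riemannian manifold and $\{\phi_t\}$ a $C^\infty$ flow on $M$. Throughout, $\Lambda$ is a compact hyperbolic set without fixed points. We assume that it is locally maximal, that is, it contains every orbit that stays close to it.

Fix a positive weight $\psi\in C^2(M)$ and write $\nu(h)=\int h\,d\nu$. Let $\mathcal M$ be the set of finite invariant measures on $\Lambda$ with $\nu(\psi)=1$. For continuous $u$ put
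\[
\beta(u)=\min_{\nu\in\mathcal M}\nu(u),\qquad A(\nu)=\nu(u)-\beta(u).
\]
We call $\nu$ \emph{minimizing} if $A(\nu)=0$. Up to normalization, these are the measures that minimize $\nu(u)/\nu(\psi)$, as in \cite{H2}.

Let $\PP$ be the set of $u\in C^1(M)$ for which one periodic measure is the unique minimizing measure of all functions $C^1$-close to $u$. This set is open. A Borel subset $S$ of a Fr\'echet space is \emph{prevalent} if there is a random vector $\xi$ with compactly supported law such that, for every $v$, almost surely $v+\xi\in S$. Prevalent sets are dense \cite{HSY}.

\begin{defn}
Let $\mu$ be ergodic and not periodic. Let $\la^s_-\le\la^s_+$ be its extreme contraction rates and $\la^u_-\le\la^u_+$ its extreme expansion rates. Its \emph{spread} and \emph{overlap} are
\[
\Gamma(\mu)=\frac{\max(\la^s_+,\la^u_+)}{\min(\la^s_-,\la^u_-)},\qquad
\omega(\mu)=\frac{\min(\la^s_+,\la^u_+)}{\max(\la^s_-,\la^u_-)}.
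\]
A \emph{fast stable pair} consists of distinct $x,y\in\supp\mu$ with
\[
\limsup_{t\to+\infty}\tfrac1t\log d(\phi_tx,\phi_ty)<-\la^s_-.
\]
Fast unstable pairs are defined by reversing time.
\end{defn}

Let $e_1,e_2,\dots$ be an orthonormal basis of Laplace eigenfunctions on $M$, ordered by eigenvalue. Let $t_j$ be independent and uniform in $[-1,1]$, and set
\begin{equation}\label{E:xi}
\xi=\sum_j a_jt_je_j,\qquad a_j=\delta j^{-s}.
\end{equation}
Here $\delta>0$ is arbitrary, and $s$ is any number with $\sum a_j\|e_j\|_{C^2}<\infty$.

\begin{thm}\label{T:main}
There is a universal non-increasing function $\e:[1,\infty)\to(0,1)$ for which the following holds. Call a non-periodic ergodic measure $\mu$ \emph{exceptional} if
\[
\omega(\mu)\ge1+\e(\Gamma(\mu)),
\]
and its support is uniquely ergodic and contains both a fast stable pair and a fast unstable pair.
\begin{itemize}
\item[I)] For every $u_0\in C^2(M)$, almost surely either $u_0+\xi\in\PP$, or $u_0+\xi$ has a unique minimizing measure and this measure is exceptional.
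\item[II)] If $\Lambda$ carries no exceptional measure, then $\PP\cap C^r(M)$ is open, dense and prevalent in $C^r(M)$ for every $r\in[2,\infty]$.
\end{itemize}
\end{thm}

Theorem A follows because $\omega(\mu)\le\min(\la^s_+/\la^s_-,\la^u_+/\la^u_-)$. Part II also covers sets with arbitrary rates that have no fast pairs on one of the two sides.

\section{Properties of typical minimizing measures}\label{S:tools}

The lemmas of this section are proved in Section \ref{S:tech}. The letter $C$ denotes constants that may depend on the flow, the observable and the coding introduced below.

\subsection{Random perturbations}
Let $u_0\in C^2(M)$ and $u=u_0+\xi$.

\begin{lem}\label{L:random}
There is $R_0$ such that almost surely $u$ has a unique minimizing measure $\mu$ and
\begin{equation}\label{E:rigid}
|(\nu-\mu)(h)|\le C\|h\|_{C^{R_0}}A(\nu)^\alpha\qquad(\nu\in\mathcal M,\ h\in C^{R_0}(M))
\end{equation}
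holds with $\alpha=1/2$.

Call a set $\mathcal Z\subset\mathcal M$ \emph{thin} if it is covered by $e^{o(n)}$ balls of radius $e^{-n}$ in the dual norm of $C^1(M)$. For each fixed thin $\mathcal Z$, almost surely $\mu\in\mathcal Z$ implies \eqref{E:rigid} for every $\alpha<1$, with $C$ depending on $\alpha$.
\end{lem}

\begin{lem}\label{L:lock}
Almost surely, if $u$ has a periodic minimizing measure then $u\in\PP$.
\end{lem}

\subsection{Coding}
For the rest of this section, $u\in C^2(M)$ satisfies \eqref{E:rigid} with $\alpha=1/2$, and $\mu$ is not periodic.

We use the Ma\~n\'e--Conze--Guivarc'h lemma (see \cite{J}): on an irreducible subshift of finite type, a H\"older function with nonnegative integral for all invariant measures is cohomologous to a nonnegative H\"older function. Applied in Bowen's coding of the basic set containing $\supp\mu$, it shows that every invariant measure on $\supp\mu$ is minimizing. So $\supp\mu$ is uniquely ergodic, hence minimal. Minimal subsets of basic sets of flows are one-dimensional \cite{Bow}.

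We can therefore choose an open subset $V$ of a smooth transversal disc which meets $\supp\mu$ in a Cantor set and whose boundary misses $\supp\mu$. We regard $V$ as a subset of $\R^d$ of diameter at most $1$. The first return map $f$ to $V$ is a smooth diffeomorphism near this hyperbolic Cantor set. Cutting the Cantor set into small clopen pieces conjugates $f$ on it to an infinite minimal subshift $K$.

Call a word \emph{allowed} if it occurs in $K$. Let $\Sigma_n$ be the set of sequences all of whose words of length $n$ are allowed. For large $n$, shadowing embeds $\Sigma_n$ in $V\cap\Lambda$. Passing to blocks, we obtain an irreducible one-step subshift of finite type $\Sigma\supset K$, which we call a \emph{coding}. We identify $\Sigma$ with its image in $\R^d$ and the shift $\si$ with $f$.

A coding is \emph{refined} by increasing $n$ and using longer centred blocks. This makes the one-symbol cylinders as small, and as close to $K$, as we wish. All the discs and open sets can be taken from a countable family fixed in advance, so there are only countably many codings.

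We also write $\mu$ for the invariant probability on $K$. Let $2\la$ be the smallest rate of $f$ for $\mu$, put $\vt=e^{-\la}$, and measure all exponents of $f$ in units of $\la$. This changes neither $\Gamma(\mu)$ nor $\omega(\mu)$. Fix an integer $\ka\ge2\Gamma(\mu)+1$, so that all rates lie in $[2,\ka-1]$.

The \emph{past} and \emph{future} of $x\in\Sigma$ are $x_{(-\infty,0)}$ and $x_{[0,\infty)}$. We write $(p,y)$ for the point with past $p$ and future $y$. Over a uniquely ergodic system, a continuous subadditive cocycle grows uniformly at most at its average rate \cite{F}. Hence, given $0<\theta'<\la^s_-$ and $\theta''>\la^s_+$, on a sufficiently refined coding
\begin{equation}\label{E:rates}
C^{-1}\vt^{\theta''k}|x-x'|\le|\si^kx-\si^kx'|\le C\vt^{\theta'k}|x-x'|\qquad(k\ge0)
\end{equation}
whenever $x,x'$ have the same future. The same bounds hold for $Df^k$ on $E^s$, and the corresponding ones hold in backward time on the unstable side. We always assume these bounds with $\theta'=1$ and $\theta''=\ka$. In particular
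\begin{equation}\label{E:sep}
|x-x'|\le C\vt^n\ \text{ if }x_{[-n,n]}=x'_{[-n,n]},\qquad |x-x'|\ge C^{-1}\vt^{\ka n}\ \text{ otherwise}.
\end{equation}

Let $F$ and $\Psi$ be the integrals of $u-\beta(u)\psi$ and of $\psi$ up to the first return. They are $C^2$ near $\Sigma$. Spreading a smooth function $H$ on $\R^d$ along a short flow box, we get from \eqref{E:rigid} a bound for $\nu(H)/\nu(\Psi)-\mu(H)/\mu(\Psi)$. Combining it with the case $H=1$ gives, for invariant probabilities $\nu$ on $\Sigma$,
\begin{equation}\label{E:rigid2}
|(\nu-\mu)(H)|\le C\|H\|_{C^{R_0}}\,\nu(F)^\alpha .
\end{equation}

\subsection{Linear recurrence}
Let $W(n)$ be the number of allowed words of length $n$. Since $K$ is infinite, $W(n)>n$. Let $P(n)$ be the least period of a point of $\Sigma_n$. In a sequence from $\Sigma_n$, two occurrences of a word of length $n$ are at least $P(n)$ apart, because the block between them can be repeated periodically.

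\begin{lem}\label{L:LR}
There are constants $C_0,C$ such that for all large $m$:
\begin{itemize}
\item[(a)] all invariant probabilities on $\Sigma_{C_0m}$ give the same frequencies to words of length $m$;
\item[(b)] $m/C\le P(m)\le W(m)\le Cm$;
\item[(c)] every allowed word of length $Cm$ contains all allowed words of length $m$.
\end{itemize}
Moreover $\mu$ lies in one of countably many thin sets which do not depend on $u$.
\end{lem}

Thus an allowed word of length $m$ has frequency comparable to $1/m$, and this frequency is a rational number with denominator $O(m)$. It follows that the word has $O(t)$ allowed extensions to a given window of length $tm$.

\subsection{A metric on futures}

\begin{lem}\label{L:max}
Let $\theta\in\R$ not be a Lyapunov exponent of $\mu$. On a sufficiently refined coding the following holds. Let $x\in\Sigma$. For $0\le k<b$ let $A_k$ be the average of $Df$ over a segment joining two points of $\Sigma$ with zeroth symbol $x_k$. If $v_{k+1}=A_kv_k+r_k$, then
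\[
\max_{0\le k\le b}\vt^{\theta k}|v_k|\le C\Big(|v_0|+\vt^{\theta b}|v_b|+\max_{k<b}\vt^{\theta k}|r_k|\Big).
\]
\end{lem}

Fix $\theta\in(1,\la^s_-)$ which is not an exponent. Let $\Sigma^+$ and $K^+$ be the sets of futures. Choose an admissible past for each symbol, and let $[y]$ be the future $y$ preceded by the past chosen for $y_0$. Let $b(y,y')$ be the length of the longest common prefix of $y$ and $y'$. Define a metric $\Delta$, and the \emph{level} $\ell$ of a pair, by
\[
\Delta(y,y')=\max\big(|[y]-[y']|,\ \vt^{\theta b(y,y')}\big)=\vt^{\ell(y,y')}.
\]
A high level means that the two futures are close.

\begin{lem}\label{L:rect}
On a sufficiently refined coding there is $\gamma>0$ such that the following hold. Let $b=b(y,y')\ge1$, let $p,p'$ be admissible pasts for $y$, and let $H$ be $C^2$.
\begin{itemize}
\item[(a)] $\Delta(y,y')$ is comparable to $\max(|(p,y)-(p,y')|,\vt^{\theta b})$.
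\item[(b)] For $k\ge0$ and $H_k=H\circ\si^k$,
\[
|H_k(p,y)-H_k(p,y')-H_k(p',y)+H_k(p',y')|\le C\|H\|_{C^2}\vt^{\gamma k}\Delta(y,y').
\]
\item[(c)] $H=H^++g-g\circ\si$ on $\Sigma$, where $g$ is continuous and $H^+$ is a function of the future with $\Delta$-Lipschitz constant at most $C\|H\|_{C^2}$.
\item[(d)] If an invariant probability $\nu$ on $\Sigma^+$ is supported within distance $\vt^L$ of $K^+$, then $\nu(F)\le C\vt^L$.
\end{itemize}
\end{lem}

By (a) and \eqref{E:rates}, for every word $w$ that may precede both $y$ and $y'$,
\begin{equation}\label{E:level}
b(y,y')-C\le\ell(y,y')\le\ka\, b(y,y'),\qquad
|w|-C\le\ell(wy,wy')-\ell(y,y')\le\ka|w|+C .
\end{equation}
So inverse branches contract $\Delta$. Hence a closed pseudo-orbit in $\Sigma^+$ with jumps at most $\delta<1$ lies within $C\delta$ of the periodic orbit with the same symbols.

\subsection{Change of scale}
For a signed measure $\zeta$ on $\R^d$ and an integer $R$, put
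\[
\|\zeta\|_\rho=\sup\Big|\int h\big(\vt^{-\rho}(y-x)\big)\,d\zeta(y)\Big|.
\]
The supremum is over $x\in\R^d$ and over $h$ supported in the unit ball with $\|h\|_{C^R}\le1$.

\begin{lem}\label{L:scale}
Given integers $k,B\ge1$ and $R\ge2k$, there is $T$ such that the following holds for $\rho\ge T$. Let $\nu,\nu'$ be invariant probabilities on $\Sigma$ and $\zeta=\nu-\nu'$. Suppose that each ball of radius $\vt^{\rho/2}$ contains at most $k$ points of $\supp\nu$, and meets $\supp\nu\cup\supp\nu'$ in a set covered by $B$ balls of radius $\vt^{2\rho}$. Then for some integer $1\le t\le T$,
\[
\|\zeta\|_\rho\le\vt^{-3\ka\sqrt k\,t}\,\|\zeta\|_{\rho-t}.
\]
\end{lem}

The square root matters. We shall have $k$ proportional to $1/\rho$, and $\rho^{-1/2}$ is integrable at $0$ while $\rho^{-1}$ is not.

\section{Proof of Theorem \ref{T:main}}\label{S:main}

\subsection{Proof of Part I)}
By Lemmas \ref{L:random}, \ref{L:lock} and \ref{L:LR}, almost surely either $u\in\PP$, or $\mu$ is not periodic and \eqref{E:rigid} holds for every $\alpha<1$. We prove the following.

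\begin{prop}\label{P:main}
For each integer $\ka\ge3$ there is $\e_\ka\in(0,1)$ with this property. Suppose that $\mu$ is not periodic, that $2\Gamma(\mu)+1\le\ka$, and that \eqref{E:rigid} holds for all $\alpha<1$. Then
\[
\min(\la^s_+,\la^u_+)\ge(1+\e_\ka)\la^s_-,
\]
and $\supp\mu$ contains a fast stable pair.
\end{prop}

The hypotheses are unchanged when time is reversed. Applying the proposition in both directions gives Part I, with $\e(\Gamma)=\min\{\e_\ka:3\le\ka\le2\Gamma+2\}$.

We call a constant \emph{uniform} if it depends only on $\ka$. The proof produces a uniform $c_2\in(0,1)$, and we define $\e_\ka$ by $(1+\e_\ka)^3=1+c_2$. Choose $\theta$ and $\theta_*$, neither of them a rate, with
\begin{equation}\label{E:theta}
\frac{\la^s_-}{1+\e_\ka}<\theta<\la^s_-,\qquad (1+\e_\ka)\la^s_-<\theta_*<(1+c_2)\theta .
\end{equation}
Refine the coding so that Lemma \ref{L:rect} holds for $\theta$ and Lemma \ref{L:max} holds for $-\theta_*$. We also require \eqref{E:rates} with $\theta''=\theta_*$ if $\theta_*>\la^s_+$, and its unstable version if $\theta_*>\la^u_+$. Lengths proportional to a large parameter are rounded to integers without comment.

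\subsubsection{An estimate independent of the regularity}
By Lemma \ref{L:LR}, the number $\varrho=\liminf P(n)/n$ is positive and finite. Let $Y_L$ be the set of periodic points of $\Sigma^+$ whose orbit stays within $\vt^L$ of $K^+$. By \eqref{E:level}, their words of length at most $L/\ka$ are allowed.

A \emph{test function of width $n$} is a product $1_EH_0$, where $E\subset\Sigma$ is determined by the symbols in $[-n,n]$, and $H_0$ is either $1$ or a coordinate function of $\R^d$.

\begin{prop}\label{P:eff}
Fix $X\ge1$ and $\eta>0$, and let $L$ be large. Let $\nu$ be the measure on an orbit in $Y_L$ of period at most $X\varrho L$. Then every test function $H$ of width $n\ge\eta L$ satisfies
\[
|(\nu-\mu)(H)|\le\vt^{\,L-13\ka^2\sqrt{XLn}}.
\]
\end{prop}

\begin{proof}
We may assume $n\le L/(16\ka^2)$, since otherwise the bound is trivial. Let $\zeta=\nu-\mu$ and take a small $\eta'>0$. Consider scales $\eta'L\le\rho\le2\ka n$.

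By \eqref{E:sep}, points of $\Sigma$ in a ball of radius $\vt^{\rho/2}$ share a central word of length $\rho/\ka-C$. The periodic orbit returns to such a word after at least $\varrho\rho/(2\ka)$ steps. So it has at most $k=\lfloor2\ka XL/\rho\rfloor$ points in the ball. The word has boundedly many allowed extensions to $[-3\rho,3\rho]$, which gives the covering hypothesis of Lemma \ref{L:scale}. The values of $k$ are bounded in terms of $\eta'$, so we can use one $R\ge R_0$ and one $T$ for all of them.

Apply the lemma repeatedly, from $\rho=2\ka n$ until we reach a scale $\rho_0\le\eta'L$. The exponents add up to at most
\[
3\ka\int_0^{2\ka n}\sqrt{2\ka XL/\rho}\;d\rho=12\ka^2\sqrt{XLn}.
\]
At the last scale, \eqref{E:rigid2} with $\alpha=1-\eta'$ and Lemma \ref{L:rect}(d) give $\|\zeta\|_{\rho_0}\le C\vt^{L-(R_0+1)\eta'L}$.

Finally, the support of $\zeta$ is covered by $O(L)$ balls of radius $\vt^{2\ka n}$, and $1_E$ is constant on the part of $\Sigma$ in any such ball. A partition of unity gives $|\zeta(H)|\le CL\|\zeta\|_{2\ka n}$. It remains to choose $\eta'<\eta$ with $(R_0+1)\eta'<\sqrt\eta$.
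\end{proof}

\subsubsection{A shortest periodic orbit}
Let $T(L)$ be the least period in $Y_L$. By \eqref{E:level}, $P(L/\ka)\le T(L)\le P(L+C)$. So $\tau=\liminf T(L)/L$ lies in $(0,\varrho]$. From now on $N\to\infty$ along a sequence with $T(N)/N\to\tau$.

Let $q\in Y_N$ have period $T(N)\le2\varrho N$, let $\nu$ be the measure on its orbit, and put $\zeta=\nu-\mu$. Distinct points of this orbit have level less than $0.6N$. Otherwise we could close up the shorter of the two arcs between them and get $T(0.6N-C)\le T(N)/2$, contrary to the definition of $\tau$.

Put $c_1=10^{-4}\ka^{-4}$. By Proposition \ref{P:eff}, the frequencies under $\nu$ and $\mu$ of a word of length at most $c_1N$ differ by at most $\vt^{N/2}$. Both are rational with denominators $O(N)$, so they are equal. In particular all allowed words of that length occur in $q$. Hence $T(N)\ge c_1N$ and $\varrho\ge c_1$.

Put $t_0=c_1N/(20\ka)$. A word of length $t_0$ occurs at most $T(N)/P(t_0)\le100\ka/c_1$ times per period of $q$. So it has at most that many allowed extensions by $t_0$ symbols on either side. Iterating, we find a uniform $B$ such that it has at most $B$ allowed extensions by $2N$ symbols on both sides. Consequently
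\begin{equation}\label{E:W}
W(2N)\le BT(N)\le2B\varrho N .
\end{equation}

Let $\Omega\subset\Sigma$ be the union of $K$ and the orbit of $q$, and let $\Omega^+$ be its set of futures. Call $E\subset\Omega^+$ \emph{$L$-isolated} if $\ell(y,y')\le L$ for all $y\in E$ and $y'\in\Omega^+\setminus E$. Define
\[
L^*=\inf\{L:\ \zeta(E)\ne0\text{ for some $L$-isolated set }E\}.
\]
The $L$-isolated sets are the unions of \emph{$L$-classes}, the classes of the equivalence relation generated by $\ell>L$. The set $\Omega^+$ is covered by $O(N)$ sets of diameter $O(\vt^N)$. So for $L\le N$ an $L$-class has diameter $O(N\vt^L)$. We claim that
\begin{equation}\label{E:Lstar}
c_1N-C\le L^*\le0.7N .
\end{equation}

The lower bound holds because an $L$-isolated set is a union of cylinders of length $L+C$. Suppose that the upper bound fails. Each $0.7N$-class has positive $\mu$-measure, so it meets the orbit of $q$. Thus each $y\in K^+$ is within $O(N\vt^{0.7N})$ of some $\si^iq$. By the separation of the orbit, the point of the orbit so close to $\si y$ must be $\si^{i+1}q$. Iterating gives $y=\si^iq$, which is absurd.

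\subsubsection{A polygon}
For $x,x'\in\Omega$ let $\ell_t(x,x')$ be the level of the futures of $\si^tx$ and $\si^tx'$. Choose an $(L^*+1)$-class $E$ with $\zeta(E)\neq0$, and a point $x^0\in\Omega$ whose future is in $E$. Let $\cS_0$ be the set of $x\in\Omega$ that agree with $x^0$ on $[t_0,2t_0)$. By \eqref{E:level} and \eqref{E:Lstar},
\begin{equation}\label{E:agree}
|t|\le t_0\ \text{ and }\ \ell_t(x,x')\ge L^*/2\quad\Longrightarrow\quad x,x'\text{ agree on }[t,2t_0).
\end{equation}
Each $x\in\cS_0$ has $\ell_{-t_0}(x,x')\ge N$ for some $x'\in K\cap\cS_0$. So $\cS_0$ is a union of at most $B$ \emph{pieces}, each of which meets $K$. Two points in one piece agree on $[-t_0,2t_0)$ and have $\ell_t\ge0.89N$ for $|t|\le t_0$.

For $x,x'\in\cS_0$ let $a(x,x')$ be the least $t\ge-t_0$ such that they agree on $[t,2t_0)$. Put
\[
\ell_*(x,x')=\min\big(\ell_{\max(a,0)}(x,x'),\,0.8N\big).
\]
Up to bounded errors, $a$ and $\ell_*$ depend only on the two pieces.

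Let $\Theta$ be a large uniform constant, to be fixed below. Define $m_0=t_0$ and $m_{i+1}=m_i^2/(\Theta^2N)$. One of the first $4B^2+1$ intervals $[m_{i+1},m_i)$ contains no value of $|a|$ or of $|\ell_*-L^*|$. Call it $[m,J)$. Then, for a uniform $c_2>0$,
\begin{equation}\label{E:gap}
m\ge c_2N,\qquad \Theta m\le J=\Theta\sqrt{Nm}\le t_0,\qquad |a|,\ |\ell_*-L^*|\notin[m,J).
\end{equation}
This is the constant $c_2$ used in \eqref{E:theta}. For pairs with $a<m$, \eqref{E:level} and \eqref{E:gap} give
\begin{align}
\ell_m>L^*-J/2\ &\Longrightarrow\ \ell_*>L^*-m\ \Longrightarrow\ \ell_m\ge L^*-2\ka m,\label{E:G1}\\
\ell_m>L^*+2m\ &\Longrightarrow\ \ell_m\ge L^*+J/2.\label{E:G2}
\end{align}

Let $\cS$ be the set of $x\in\cS_0$ with $a(x,x^0)<m$ and $\ell_*(x,x^0)>L^*-m$. Two points of $\cS$ are in the same \emph{row} if $a\le-m$, and then $a\le-J$. They are in the same \emph{column} if $\ell_m>L^*+2m$. Both are equivalence relations, the second by \eqref{E:G2}. A \emph{cell} is the intersection of a row and a column. A cell contains every piece that it meets. So there are at most $B$ nonempty cells, and each meets $K$.

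\emph{Every row has $\zeta$-measure zero.} Let $x\in\cS$, $x'\in\Omega$ and $\ell_{-m}(x,x')>L^*-1$. By \eqref{E:agree}, $x'\in\cS_0$ and $a(x,x')\le-m$. Also $\ell_m(x',x^0)\ge L^*-2\ka m-C$, so $x'\in\cS$ by \eqref{E:G1}. Hence a row consists of the points whose future from time $-m$ lies in a certain $(L^*-1)$-isolated set. The claim follows from the invariance of $\zeta$.

\emph{Every column has $\zeta$-measure zero.} Let $x\in\cS$, $x'\in\Omega$ and $\ell_{4m}(x,x')>L^*-1$. Then $x'\in\cS_0$ and $a(x,x')\le4m$, so $a(x,x')<m$ by \eqref{E:gap}. Therefore $\ell_m(x,x')\ge L^*+3m-C$, and $x'$ lies in $\cS$ and in the column of $x$. We conclude as for rows.

\emph{Some cell has nonzero $\zeta$-measure.} The points with future in $E$ lie in $\cS$, because $E$ has diameter $O(N\vt^{L^*})$. They form a union of cells, because $\ell_0>L^*+1$ within a cell.

Consider the bipartite graph whose vertices are the rows and columns and whose edges are the cells of nonzero measure. It has an edge and no vertex of degree one, so it contains a cycle. We get distinct rows $\mathcal R_i$ and distinct columns $\mathcal C_i$, indexed by $i\in\mathbb Z/l\mathbb Z$ with $2\le l\le B$, such that $\mathcal R_i\cap\mathcal C_i$ and $\mathcal R_i\cap\mathcal C_{i+1}$ meet $K$.

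Take $x_i\in\mathcal R_i\cap\mathcal C_i\cap K$ and write $\si^mx_i=(p_i,y_i)$. The vertices of our polygon are
\[
z_i^+=(p_i,y_i)\in K,\qquad z_i^-=(p_i,y_{i+1}).
\]
They have the following properties.
\begin{itemize}
\item[(P1)] Any two of the pasts $p_i$ differ somewhere in $[-2m,0)$.
\item[(P2)] $L^*-2\ka m\le\ell(y_i,y_j)\le L^*+2m$ for $i\ne j$.
\item[(P3)] $z_i^-$ agrees on $[-J,0)$ with a point of $K$ whose future has level at least $L^*+J/2$ with $y_{i+1}$.
\end{itemize}

\subsubsection{The alternating sum is small}
Define
\[
Q(H)=\sum_{t\in\mathbb Z}\ \sum_i\big(H(\si^tz_i^+)-H(\si^tz_i^-)\big).
\]
For H\"older $H$ the inner sums decay exponentially in both directions. Put
\[
m'=4\ka m,\qquad n=5m'/c_1 .
\]
We take $\Theta$ so large that $n\le J$. We claim that if $\Theta$ is a large enough uniform constant, then
\begin{equation}\label{E:small}
|Q(H)|\le\vt^{L^*}\quad\text{for every test function $H$ of width $2n$}.
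\end{equation}

By \eqref{E:sep}, $H$ has an extension with $C^2$ norm at most $C\vt^{-4\ka n}$. We may replace $H$ by $H^+$ in $Q$, since the coboundary contributes nothing. The terms with $t\ge0$ then vanish. Put $L=L^*+J/3$. By (P2) and \eqref{E:level}, the terms with $t<-J$ add up to at most $C\vt^{L-4\ka n}$.

Let $\gamma_i^\pm$ be the orbit segment in $\Sigma^+$ formed by the futures of $\si^tz_i^\pm$ for $-J\le t<0$. The starting points of $\gamma_i^+$ and $\gamma_i^-$ have level at least $L^*+J/2$. By (P3), both segments stay within $C\vt^{L^*+J/2}$ of $K^+$. Using overlapping allowed words of length $2N$, join $y_i$ to the start of $\gamma_i^+$ by a pseudo-orbit $\pi_i$ in $K^+$. It has length at most $W(2N)$ and jumps $O(\vt^{2N})$. Consider the closed pseudo-orbits
\[
\gamma_1^+\pi_1,\ \dots,\ \gamma_l^+\pi_l\qquad\text{and}\qquad\gamma_1^-\pi_2\,\gamma_2^-\pi_3\cdots\gamma_l^-\pi_1 .
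\]
The remaining terms of $Q(H)$ equal the sum of $H^+-\mu(H)$ over the first $l$ of them minus its sum over the last.

Each of these pseudo-orbits lies within $\vt^L$ of a periodic orbit in $Y_L$. By \eqref{E:W} its length is at most $X\varrho L$, where $X=3B^2/c_1^2$. Proposition \ref{P:eff} gives
\[
|Q(H)|\le CN\big(\vt^{L-13\ka^2\sqrt{2XLn}}+\vt^{L-4\ka n}\big).
\]
Here $L\le N$, the ratio $n/m$ and $X$ are uniform and independent of $\Theta$, and $L-L^*=\frac13\Theta\sqrt{Nm}$. So \eqref{E:small} holds for a large uniform $\Theta$, which we now fix.

\subsubsection{The sides of the polygon are fast}
Let $b$ be the length of the common prefix of all the $y_i$, and put $\bar\Delta=\vt^{L^*-2\ka m}$. By (P2), $b\ge10t_0$ and $\vt^{\theta b}\le\bar\Delta$. The polygon is the sum of the rectangles with pasts $p_i,p_1$ and futures $y_i,y_{i+1}$. So Lemma \ref{L:rect} and \eqref{E:rates} give
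\begin{equation}\label{E:bulk}
\sum_{t<0}\sum_i|\si^tz_i^+-\si^tz_i^-|
+\sum_{0\le t<b}\Big|\sum_i(\si^tz_i^+-\si^tz_i^-)\Big|
+\sum_{t\ge b}\sum_i|\si^tz_{i+1}^+-\si^tz_i^-|\le C\bar\Delta .
\end{equation}

\medskip
\noindent{\bf Claim 1.} {\it $|(p_1,y_i)-(p_1,y_j)|\le\vt^{L^*+10\ka m}$ for all $i,j$.}

\begin{proof}
Suppose not. Since $n\ge(12\ka+2)m$, the offending distance is at least $C^{-1}\vt^{-2m}\bar\Delta$ at time $n$. By the triangle inequality and Lemma \ref{L:rect}(b),
\[
U:=\max_i|\si^nz_i^+-\si^nz_i^-|\ge\vt^{-m}\bar\Delta .
\]
Fix $i$ attaining the maximum, and a coordinate $H_0$ in which these two points differ by at least $U/\sqrt d$. Let $w$ be the word of $z_i^+$ on $[-m',n]$. Let $H(x)=H_0(x)$ if $x_{[-m'-n,0]}=w$, and $H(x)=0$ otherwise. We split $Q(H)$ according to $t$.

For $t\ge n+m'$, the condition defining $H$ involves only the future of a vertex. It is the same for all vertices if $t<b$, and it is always the same for $z_{j+1}^+$ and $z_j^-$. By \eqref{E:bulk} these terms total $O(\bar\Delta)$.

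For $t<n+m'$, the condition is the same for $z_j^+$ and $z_j^-$. At $t=n$ it holds only for $j=i$, by (P1). It cannot hold when $0<|t-n|<m'$. Indeed the allowed common prefix would then contain two occurrences of a word of length $n/2$ at distance less than $m'$, whereas $P(n/2)>c_1n/4>m'$. For $t\le n-m'$ each term is $O(\vt^{n-t}U)$, and these terms total $o(U)$.

Thus $|Q(H)|\ge U/(2\sqrt d)>\vt^{L^*}$, contradicting \eqref{E:small}.
\end{proof}

By Claim 1, (P2) and Lemma \ref{L:rect}(a), for $i\ne j$,
\begin{equation}\label{E:b}
L^*-2\ka m\le\theta\, b(y_i,y_j)\le L^*+2m+C .
\end{equation}
So any two of the futures $y_i$ differ somewhere in $[b,b+m')$. This is the mirror image of (P1).

\medskip
\noindent{\bf Claim 2.} {\it $|\si^b(p_i,y_1)-\si^b(p_j,y_1)|\le\vt^{L^*+10\ka m}$ for all $i,j$.}

\begin{proof}
Otherwise, as before, $U:=\max_i|\si^{b-n}z_{i+1}^+-\si^{b-n}z_i^-|\ge\vt^{-m}\bar\Delta$. Choose $i$ and $H_0$ accordingly. Let $w$ be the word of $y_{i+1}$ on $[b-n,b+m')$, and let $H$ be $H_0$ times the indicator of $x_{[0,n+m')}=w$.

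For $t\le b-n-m'$ the indicator is the same for $z_j^+$ and $z_j^-$, and for all vertices if also $t\ge0$. These terms total $O(\bar\Delta)$ by \eqref{E:bulk}. For larger $t$ the indicator depends only on the future. At $t=b-n$ it selects $y_{i+1}$. It vanishes when $0<|t-(b-n)|<m'$, for the same reason as in Claim 1. The terms with $t\ge b-n+m'$ total $o(U)$. Again \eqref{E:small} is contradicted.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{P:main}]
By \eqref{E:b} and $m\ge c_2N$,
\begin{equation}\label{E:fast}
L^*+10\ka m\ge(1+c_2)\,\theta\,(b+2m).
\end{equation}

Take $i,j$ with $b(y_i,y_j)=b$. The points $(p_1,y_i)$ and $(p_1,y_j)$ are a definite distance apart at time $b$. By Claim 1 and \eqref{E:fast}, their distance grows by a factor at least $C^{-1}\vt^{-(1+c_2)\theta b}$ in $b$ steps. Since $(1+c_2)\theta>\theta_*$ and $b\to\infty$, our choice of coding rules out $\la^u_+<\theta_*$.

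The vertices $z_1^+=(p_1,y_1)$ and $z_l^-=(p_l,y_1)$ differ for the last time in $[-2m,0)$. Shift both so that this time becomes $-1$, and call the results $x,x'$. They have the same future, and $|x-x'|\ge C^{-1}$. By Claim 2 and \eqref{E:fast}, at some time $b'\in[b,b+2m]$ their distance is at most $\vt^{(1+c_2)\theta b'}$. This rules out $\la^s_+<\theta_*$. With \eqref{E:theta}, the inequality of the proposition follows.

Lemma \ref{L:max} with exponent $-\theta_*$ now gives $|\si^kx-\si^kx'|\le C\vt^{\theta_*k}$ for $0\le k\le b'$. Let $N\to\infty$ along a subsequence. By (P3), $x$ and $x'$ converge to distinct points of $K$ that satisfy this bound for all $k\ge0$. Their $k$-th return times differ by $O(\vt^{\theta_*k})$. Sliding one point along the flow by the sum of these differences produces a fast stable pair.
\end{proof}

\subsection{Proof of Part II)}
Openness holds by definition. For finite $r$, take $s$ so large that $\sum a_j\|e_j\|_{C^r}<\infty$. Then the law of $\xi$ is compactly supported in $C^r(M)$, and Part I gives prevalence.

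Let $r=\infty$. For each $k\ge3$ choose a series \eqref{E:xi} with $\sum a_j\|e_j\|_{C^k}\le2^{-k}$. The set $\{\|v\|_{C^3}\le k\}$ has compact closure in $C^2(M)$. For each $v$ in this closure there is $\eta>0$ such that, with probability at least $1-2^{-k}$, the $C^1$-ball of radius $\eta$ about $v+\xi$ lies in $\PP$. By compactness, a single partial sum $\xi_k$ of the series satisfies
\[
\mathbb P(v+\xi_k\in\PP)\ge1-2^{-k}\qquad\text{whenever }\|v\|_{C^3}\le k .
\]
Take the $\xi_k$ independent. Their sum $\xi_\infty$ has compactly supported law in $C^\infty(M)$. For $u\in C^\infty(M)$ and large $k$, conditioning on the other summands gives $\mathbb P(u+\xi_\infty\in\PP)\ge1-2^{-k}$. So this probability is $1$. \qed

\section{Proofs of technical lemmas}\label{S:tech}

\subsection{Proof of Lemma \ref{L:random}}
Fix $j$ and all $t_i$ with $i\ne j$. Let $\varphi(t)$ be the value of $\beta(u)$ when $t_j=t\in\R$. This function is concave, and its right derivative $\varphi'$ is bounded independently of $j$. Almost surely $\varphi$ is differentiable at $t_j$, and then $\varphi'(t_j)=a_j\mu(e_j)$ for every minimizing $\mu$.

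For $\nu\in\mathcal M$ and $x>0$ we have $\varphi(t_j\pm x)\le\varphi(t_j)+A(\nu)\pm xa_j\nu(e_j)$. So if $\varphi'$ oscillates by at most $D$ on $(t_j-x,t_j+x)$, then
\begin{equation}\label{E:osc}
a_j|(\nu-\mu)(e_j)|\le D+A(\nu)/x .
\end{equation}

By the Hardy--Littlewood inequality, the maximal function of the measure $-\varphi''$ exceeds $j^2$ at $t_j$ with probability $O(j^{-2})$. By Borel--Cantelli, almost surely we may take $D=Cj^2x$ for all $j$ and $x$. Optimizing in $x$ gives $|(\nu-\mu)(e_j)|\le Cj^{s+1}A(\nu)^{1/2}$.

For even $R$, Weyl's law gives $|\langle h,e_j\rangle|\le C\|h\|_{C^R}j^{-R/\dim M}$, and the norms $\|e_j\|_{C^1}$ grow polynomially. Summing over $j$ proves \eqref{E:rigid} with $\alpha=1/2$ for a large $R_0$. Uniqueness of $\mu$ follows.

Now let $\mathcal Z$ be covered by $\mathcal N(n)=e^{o(n)}$ balls of radius $e^{-n}$. The numbers $a_j\nu(e_j)$ with $\nu\in\mathcal Z$ lie in $\mathcal N(n)$ intervals of length $2a_j\|e_j\|_{C^1}e^{-n}$. Their preimages under $\varphi'$ are intervals. By Borel--Cantelli, almost surely there is $c>0$ such that, for all $j$ and $n$, the point $t_j$ is at distance at least $c/(j^2n^2\mathcal N(n))$ from their endpoints. If $\mu\in\mathcal Z$, then \eqref{E:osc} gives
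\[
|(\nu-\mu)(e_j)|\le2\|e_j\|_{C^1}e^{-n}+Cj^{s+2}n^2\mathcal N(n)A(\nu).
\]
Take $e^{-n}$ comparable to $A(\nu)$ and sum over $j$ as before. \qed

\subsection{Proof of Lemma \ref{L:lock}}
This is a form of a standard argument; compare \cite{YH,H2,GSZ}. Let $\mu_O\in\mathcal M$ be carried by a periodic orbit $O$. Let $w\ge0$ be a smooth function with zero set $O$. We first show that
\begin{equation}\label{E:lock}
|(\nu-\mu_O)(h)|\le C\|h\|_{C^1}\,\nu(w)\qquad(\nu\in\mathcal M).
\end{equation}

The left side is $|\nu(g)|$, where $g=h-\mu_O(h)\psi$ has integral zero over $O$. An orbit segment in a small neighbourhood of $O$ is exponentially close to $O$ away from its ends. So the integral of $g$ over it is $O(\|h\|_{C^1})$, whatever its length. Cut a long orbit segment into pieces of unit length, and call a piece bad if it leaves the neighbourhood. The integral of $g$ is at most $C\|h\|_{C^1}$ times one plus the number of bad pieces. Each bad piece contributes a definite amount to the integral of $w$. Averaging gives \eqref{E:lock}.

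Let $\tilde w$ be a finite combination of the $e_j$ that is $C^1$-close to $w$. If $\mu_O$ is minimizing for $v$, then \eqref{E:lock} shows that $v+t\tilde w\in\PP$ for all $t>0$. So each line parallel to $\tilde w$ contains at most one $v\notin\PP$ for which $\mu_O$ is minimizing. By Fubini's theorem this event has probability zero. There are only countably many periodic orbits. \qed

\subsection{Proof of Lemma \ref{L:LR}}
The function $F$ is cohomologous to a nonnegative H\"older function, which vanishes on $K$. So $\nu(F)\le Ce^{-cn}$ for invariant probabilities $\nu$ on $\Sigma_n$. By \eqref{E:sep}, the indicator of a union $E$ of cylinders of length $m$ has a smooth extension of $C^{R_0}$ norm at most $Ce^{Cm}$. By \eqref{E:rigid2} there is an integer $C_0\ge2$ such that for large $m$
\begin{equation}\label{E:freq}
|\nu(E)-\mu(E)|\le e^{-m}\qquad\text{for all $\nu$ on }\Sigma_{C_0m}.
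\end{equation}

Bressaud and Quas \cite[Lemma 5]{BQ} proved that a one-step subshift of finite type with $a$ symbols and entropy $h$ has a periodic point of period at most $1+ae^{1-h}$. Take as symbols the allowed words of length $n$, and as transitions those of length $2n$. This subshift has entropy at least $nh_{\rm top}(K)$, so $P(n)=e^{o(n)}$. By \eqref{E:freq}, $\mu$ is concentrated on $e^{o(m)}$ cylinders of length $m$ and so has zero entropy. By unique ergodicity $W(n)=e^{o(n)}$.

Let $G_n$ be the graph whose vertices and edges are the allowed words of lengths $n-1$ and $n$. Its closed walks are the periodic points of $\Sigma_n$. For $n=C_0m$, frequencies of words of length $m$ along simple cycles are rational with denominators at most $W(n)$. By \eqref{E:freq} they do not depend on the cycle. Every circulation is a nonnegative combination of simple cycles, so (a) follows.

We derive three consequences of (a).

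\emph{First, $P(C_0m)\ge W(m)$ and $P(C_0m)\ge2P(m)$.} A periodic point of $\Sigma_{C_0m}$ uses every edge of $G_m$. Since $G_m$ is not a single cycle, the corresponding walk splits into two closed walks.

\emph{Second, each allowed word $w$ of length $m$ has at least two allowed right extensions to length $C_0^2m$.} Suppose that it has only one, and let $n$ be $C_0m$ or $C_0^2m$. Every periodic point of $\Sigma_n$ contains $w$, and each occurrence of $w$ begins the same word of length $n$. So the block between two consecutive occurrences generates a periodic point of $\Sigma_n$ in which $w$ occurs once per period. By (a) this period is $1/\mu[w]$. Hence $P(C_0m)=P(C_0^2m)$, contradicting the first consequence.

\emph{Third, with $n=C_0m$,}
\begin{equation}\label{E:tree}
W(n)\ge\sum_{0\le t<P(m)}2^{\lfloor t/(C_0^2n)\rfloor}.
\end{equation}
Fix an allowed word $v$ of length $n$. Consider words $vz$ with $|z|<P(m)$ all of whose subwords of length $n$ are allowed. By the second consequence their number is at least the right side of \eqref{E:tree}. It suffices to show that the last $n$ symbols of $vz$ determine $z$.

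Suppose that $vz$ and $vz'$ have the same last $n$ symbols. Close both into periodic points of $\Sigma_n$ by the same connecting word. By (a), the numbers of occurrences of a word $w$ of length $m$ that end in $z$ and in $z'$ differ by $(|z|-|z'|)\mu[w]$. This is less than $1$ in absolute value, since $\mu[w]\le1/P(m)$. So the two paths in $G_m$ have the same first vertex and the same edges. They are shorter than $P(m)$, so they repeat no vertex, and therefore they coincide.

Put $x(m)=P(m)/m$. The first consequence and \eqref{E:tree} give $x(C_0^2m)\ge2^{c\,x(m)}$ for some $c>0$, as soon as $x(m)$ exceeds a certain constant. If $x(m)$ exceeded a larger constant for one large $m$, iteration would give tower growth. This is incompatible with $P(n)\le W(n)\le e^{Cn}$. So $P(m)\le Cm$, and (b) follows from $m<W(m)\le P(C_0m)$.

An allowed word of length $W(C_0m)+C_0m$ contains a cycle of $G_{C_0m}$, hence all allowed words of length $m$. This proves (c).

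Finally, fix a coding with $a$ symbols and an integer $k$. Consider the invariant probabilities with the following property. For every $m\ge k$, the frequencies of words of length $m$ are those of a periodic sequence that has period at most $km$ and at most $kj$ different words of each length $j\in[k,m]$. By (a) and (b), $\mu$ has this property for some $k$. For fixed $j$ the number of such sequences is at most $km\,2^{a^j}(kj)^{km/j+1}$. As $j$ is arbitrary, this number is $e^{o(m)}$. The frequencies of words of length $m$ determine the suspended measure up to $Ce^{-cm}$. So these suspensions form a thin set. \qed

\subsection{Proof of Lemma \ref{L:max}}
We first show that singular values grow uniformly on $K$. For locally constant cocycles such results are due to Damanik and Lenz \cite{DL}.

Let $\varphi_n=\log\|\wedge^jDf^n\|$ and $\chi=\lim\mu(\varphi_n)/n$. By \cite{F}, $\varphi_n\le(\chi+o(1))n$ uniformly on $K$. Suppose that for some $\delta>0$ and arbitrarily large $n$ there is $x\in K$ with $\varphi_n(x)\le(\chi-\delta)n$. By \eqref{E:sep}, the same holds up to an error $1$ at all points that agree with $x$ on $[-Cn,Cn]$. By Lemma \ref{L:LR}(c), each orbit in $K$ can be cut into blocks of lengths between $n$ and $C'n$, every other one of which has length $n$ and starts at such a point. Subadditivity gives $\chi\le\chi-\delta/(C'+1)+o(1)$, a contradiction.

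So if $\theta$ lies between two exponents, the corresponding singular values separate exponentially and uniformly. Such separation implies a dominated splitting over $K$ \cite{BG}. By \cite{F}, vectors grow uniformly faster than $\vt^{-\theta n}$ in one bundle and uniformly slower in the other. If $\theta$ is outside the range of the exponents, this holds with one bundle trivial. Thus there is $T$ with
\[
\max\big(\vt^{\theta T}|Df^T(x)v|,\ \vt^{-\theta T}|Df^{-T}(x)v|\big)\ge4|v|\qquad(x\in K,\ v\in\R^d).
\]
On a refined coding the products of the $A_k$ satisfy the same inequality with $2$ in place of $4$.

Put $w_k=\vt^{\theta k}|v_k|$ and $r=\max\vt^{\theta k}|r_k|$. Then $2w_k\le\max(w_{k-T},w_{k+T})+Cr$ for $T\le k\le b-T$. If the maximum of $w_k$ is attained in this range, it is at most $Cr$. Otherwise it is attained within $T$ steps of an end, and is at most $C(w_0+w_b+r)$. \qed

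\subsection{Proof of Lemma \ref{L:rect}}
Choose $\gamma\in(0,1)$ with $\theta+\gamma<\la^s_-$. Refine the coding so that \eqref{E:rates} holds with $\theta'=\theta+\gamma$, and Lemma \ref{L:max} holds for $\theta$ and $-\gamma$. Put
\[
v_k=\si^k(p,y)-\si^k(p,y'),\qquad v_k'=\si^k(p',y)-\si^k(p',y'),\qquad D=\max(|v_0|,\vt^{\theta b}).
\]
For $k<b$ we have $v_{k+1}=A_kv_k$ and $v'_{k+1}=A'_kv'_k$, with $\|A_k-A_k'\|\le C\vt^{(\theta+\gamma)k}$. Lemma \ref{L:max} gives $|v_k|\le C\vt^{-\theta k}D$.

The difference $d_k=v_k-v_k'$ satisfies $d_{k+1}=A_k'd_k+(A_k-A_k')v_k$. The last term is $O(\vt^{\gamma k}D)$, and $|d_b|\le C\vt^{(\theta+\gamma)b}\le C\vt^{\gamma b}D$. Lemma \ref{L:max} with exponent $-\gamma$ gives
\[
|d_k|\le C\vt^{\gamma k}(D+|v_0'|).
\]
On the other hand $C^{-1}\vt^{-k}|v_0'|\le|v_k'|\le|v_k|+|d_k|$. Taking for $k$ a large constant yields $|v_0'|\le CD$. If $b$ is smaller than that constant, this is trivial. By symmetry in $p$ and $p'$ we get (a).

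For $k<b$ the left side of (b) is at most $C\|H\|_{C^2}\big(|d_k|+\vt^{(\theta+\gamma)k}|v_k|\big)$. For $k\ge b$ it is at most $C\|H\|_{C^1}\vt^{(\theta+\gamma)k}$. This proves (b).

For (c) we use Sinai's construction. For $x$ with future $y$ put
\[
g(x)=\sum_{k\ge0}\big(H(\si^kx)-H(\si^k[y])\big),\qquad H^+(y)=H([y])+g(\si[y]).
\]
Then $H=H^++g-g\circ\si$. If $b(y,y')\ge2$, then $g(\si[y])-g(\si[y'])$ is a sum of terms as in (b) for the futures $\si y,\si y'$. The Lipschitz bound follows. It is trivial when $b(y,y')\le1$.

For (d) let $G(y)$ be the infimum of $\sum_{k<n}F^+(\si^ky')$ over all $n\ge0$ and all $y'$ with $\si^ny'=y$. Sums of $F^+$ over periodic orbits are nonnegative, so $G$ is bounded. It is $\Delta$-Lipschitz by (c) and \eqref{E:level}. The function $F^++G-G\circ\si$ is nonnegative and Lipschitz, and its $\mu$-integral is zero. So it vanishes on $K^+$, and (d) follows. \qed

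\subsection{Proof of Lemma \ref{L:scale}}
Suppose that the lemma fails. Then there are $\rho_j\ge j$ and measures $\zeta_j=\nu_j-\nu_j'$ satisfying the hypotheses, with
\begin{equation}\label{E:contra}
\|\zeta_j\|_{\rho_j-t}<\vt^{3\ka\sqrt k\,t}\,\|\zeta_j\|_{\rho_j}\qquad(1\le t\le j).
\end{equation}

\emph{Step 1: a nonzero limit.} Choose $x_j$ and $h_j$ that realize at least half of $\|\zeta_j\|_{\rho_j}$. Push $\zeta_j/\|\zeta_j\|_{\rho_j}$ forward by $y\mapsto\vt^{-\rho_j}(y-x_j)$. Along a subsequence, $x_j\to x\in\Sigma$, and each of the $B$ small balls either shrinks to a point or escapes to infinity. Let $Z_j$ be the restriction of the rescaled measure to a fixed ball that contains the unit ball and these limit points in its interior. The rest of the measure escapes to infinity. By the normalization and a partition of unity, $Z_j(g)$ is bounded for each polynomial $g$. So we may assume that $Z_j(g)\to Z(g)$ for all polynomials.

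Let $y_1,\dots,y_k$ be points of the fixed ball that include all rescaled points of $\supp\nu_j$ in it. Put $\Pi_j(y)=\prod_i|y-y_i|^2$. Kergin interpolation with each node doubled, and its integral remainder formula \cite{Mi}, give a polynomial $g_j$ of degree less than $2k$ with bounded coefficients and $|h_j-g_j|\le C\Pi_j$. The measure $Z_j$ is nonpositive away from the zeros of $\Pi_j$. Hence
\[
\tfrac12\le|Z_j(h_j)|\le|Z_j(g_j)|+C|Z_j(\Pi_j)|,
\]
and so $Z\ne0$.

We also have $Z_j(g^2)\le0$ whenever $g$ vanishes at $y_1,\dots,y_k$. Therefore the quadratic form $g\mapsto Z(g^2)$ is not positive definite on any space of dimension $k+1$.

\emph{Step 2: a moment of low stable or low unstable degree.} Use linear coordinates $y=(y_s,y_u)$ adapted to $E^s_x\oplus E^u_x$. We claim that $Z(y_s^{\mathbf a}y_u^{\mathbf b})\ne0$ for some multi-indices with $\min(|\mathbf a|,|\mathbf b|)\le\sqrt{2k}$.

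Suppose not, and put $D=\lfloor\sqrt{2k}\rfloor+1$. Then $Z(y_s^{\mathbf a}y_u^{\mathbf b})=0$ whenever $|\mathbf a|<D$ or $|\mathbf b|<D$. Let $\mathbf c=(\mathbf a,\mathbf b)$ be the first multi-index in the graded lexicographic order with $Z(y^{\mathbf c})\neq0$. Let $I$ be the set of $\mathbf c'=(\mathbf a',\mathbf b')$ with $\mathbf c'\le\mathbf c$ componentwise and $|\mathbf a'|<D/2$. Since $|\mathbf a|,|\mathbf b|\ge D$, we have $|I|\ge D(D+1)/2>k$.

For $\mathbf c',\mathbf c''\in I$ we have $Z(y^{\mathbf c'}y^{\mathbf c''})=0$, because the stable degree is less than $D$. The matrix $S=\big(Z(y^{\mathbf c'}y^{\mathbf c-\mathbf c''})\big)$ is triangular with nonzero diagonal, by the minimality of $\mathbf c$. So the Gram matrix of the monomials $y^{\mathbf c'}$ and $y^{\mathbf c-\mathbf c''}$ has the form
\[
\begin{pmatrix}0&S\\ S^{\mathsf T}&*\end{pmatrix}
\]
with $S$ invertible. It has $|I|>k$ positive eigenvalues, contradicting Step 1.

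\emph{Step 3: using the dynamics.} Suppose that $Z(y_s^{\mathbf a}y_u^{\mathbf b})\ne0$ with $|\mathbf a|\le\sqrt{2k}$. In the other case exchange the two bundles and replace $f$ by $f^{-1}$. Let $\chi$ denote fixed smooth cutoffs equal to $1$ on large balls, and set
\[
G_t(y)=y_s^{\mathbf a}\,y_u^{\mathbf b}\,\chi(\vt^{2\ka t}y_s)\,\chi(y_u).
\]
For fixed $t$, the integral of $G_t$ against the whole rescaled measure tends to $Z(y_s^{\mathbf a}y_u^{\mathbf b})$.

The inverse of $Df^t(x)$ has norm at most $C\vt^{-\ka t}$ on the stable bundle and at most $C\vt^t$ on the unstable bundle. Therefore the function
\[
y\longmapsto G_t\big(Df^t(x)^{-1}\vt^{-t}y\big)
\]
has $C^R$ norm at most $C\vt^{-2\ka|\mathbf a|t}$, with $C$ independent of $t$.

For fixed $t$ the rescaled map $f^t$ converges to $Df^t(x)$ in $C^R$ on compact sets. So for large $j$ the same bound holds, at scale $\vt^{\rho_j-t}$, for the function $G_t$ transported by $f^t$. Its integral against $\zeta_j$ is unchanged, by invariance. It meets the support of $\zeta_j$ only in the images of at most $B$ small balls, whose diameters tend to zero at this scale. A partition of unity gives, for large $j$,
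\[
\|\zeta_j\|_{\rho_j}\le C\,\vt^{-2\ka\sqrt{2k}\,t}\,\|\zeta_j\|_{\rho_j-t},
\]
with $C$ independent of $t$. Since $2\sqrt2<3$, this contradicts \eqref{E:contra} when $t$ is large. \qed

\section{Further discussions on flows with a wide overlap}\label{S:disc}

One would like Part II of Theorem \ref{T:main} for every Axiom A flow. We neither prove nor disprove that statement. The function $\e$ given by the proof is very small, so we do not reach $1/4$-pinched curvature. Part II also says nothing about the suspension of $L\times L^2$ on $\mathbb T^4$, where $L$ is a hyperbolic automorphism of $\mathbb T^2$. There every non-periodic ergodic measure has overlap $2$.

No assumption on the overlap is used in the proof of Part I. Thus, for any smooth hyperbolic flow, a typical non-periodic minimizing measure would have linearly recurrent support and would produce the polygons of Section \ref{S:main}. By Claims 1 and 2, the stable and the unstable sides of these polygons both move faster than the slowest contraction rate. Their alternating sums may then be too small to conflict with \eqref{E:small}. A proof of the full conjecture along these lines must exclude such polygons, and a counterexample must contain them.

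\end{document}
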